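\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\nil}{\varnothing}
\newcommand{\bdd}{\partial}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\defn}[1]{\textbf{#1}}

\begin{document}

\title{Recognizing stabilized Heegaard splittings is PSPACE-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that it is PSPACE-hard to decide whether a Heegaard splitting of a closed hyperbolic 3-manifold is stabilized, whether two such splittings are homeomorphic, and whether two of minimal genus are isotopic. It is also PSPACE-hard to approximate, within a fixed power of the number of tetrahedra, the number of stabilizations needed to make two minimal genus splittings isotopic. In particular, unless NP equals PSPACE, there is no polynomial-size certificate that a splitting is stabilized. The proofs rest on a construction of 3-manifolds in which the isotopies of a Heegaard surface simulate the walks in an exponentially large graph described by Boolean circuits.
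\end{abstract}

\maketitle

\section{Introduction}

Reidemeister and Singer showed that any two Heegaard surfaces for a closed orientable 3-manifold become isotopic after enough stabilizations. Much of Heegaard theory consists in running this process backwards. Scharlemann and Thompson \cite{ST-thin} simplify a Heegaard surface by untelescoping it, and Taylor and Tomova \cite{TT} extend their thin position to graphs in 3-manifolds by alternating untelescoping with destabilization and its relatives. To carry out such a procedure one must be able to tell whether a surface is stabilized. To use its output one would like to tell whether two surfaces are the same. This paper is about how hard these two questions are.

Both have been studied algorithmically. Li \cite{Li-alg} lists the Heegaard surfaces of a given genus in an atoroidal manifold, possibly with repetitions. Johnson \cite{Johnson-calc} removes the repetitions for manifolds with suitable ideal triangulations. Colding, Gabai, and Ketover \cite{CGK} remove both the repetitions and the reducible splittings for non-Haken hyperbolic manifolds. As for lower bounds, Bachman, Derby-Talbot, and Sedgwick \cite{BDS} proved that computing Heegaard genus is NP-hard, and Tillmann and Tsvietkova \cite{TiTs} recently proved NP-hardness for moving between triangulations; see \cite{Lackenby} for a survey. Many other problems about 3-manifolds lie in NP, because a disc or surface which solves them can be written down in normal coordinates. A stabilization is exhibited by a pair of discs, so one might expect the same here. We show that this expectation fails unless NP $=$ PSPACE.

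\begin{main}
Each of the following problems is PSPACE-hard. The input is a triangulation, with $t$ tetrahedra, of a closed orientable hyperbolic 3-manifold $M$, together with one or two Heegaard surfaces given as subcomplexes.
\begin{enumerate}
\item Given $\Sigma$, decide whether it is stabilized (equivalently, reducible).
\item Given $\Sigma$ and $\Sigma'$ of the same genus, decide whether some homeomorphism of $M$ takes $\Sigma$ to $\Sigma'$.
\item Given $\Sigma$ and $\Sigma'$ of minimal genus, decide whether they are isotopic.
\item Given $\Sigma$ and $\Sigma'$ of minimal genus which either are isotopic after one stabilization or are still not isotopic after $t^\epsilon$ stabilizations, decide which is the case. Here $\epsilon>0$ is a universal constant.
\end{enumerate}
\end{main}

By (1), it is PSPACE-hard to compute the Hempel distance of a splitting, or to decide whether a surface is reduced in the sense of \cite{TT}, even when the graph is empty. Since PSPACE is closed under complements, neither answer to any of the four problems has polynomial-size certificates unless NP $=$ PSPACE. Pairs of splittings needing many stabilizations were found in \cite{Bachman, HTT, Johnson-stable}; by (4), such pairs are hard to recognize. We know of no earlier PSPACE-hardness result in three-dimensional topology. (For one in dimension four, see \cite{Burke}.) We prove no upper bounds, and our construction says nothing about non-Haken manifolds or about splittings of bounded genus.

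Our manifolds contain $n$ solid tori, called switches, each of which a certain surface can cross in two ways. This gives $2^n$ surfaces $S_x$. On each side of $S_x$ lies a book of $I$-bundles, and we arrange that it is a handlebody exactly when a prescribed monotone circuit accepts $x$. Suppose one side is a handlebody, and add a tube to $S_x$ to obtain a Heegaard surface. The tube can flip a switch, slide through a book to another switch, flip that one, and so on. Thus isotopies can carry out long computations. The main work is the converse: every isotopy comes from such a computation.

In Section \ref{sec:def} we fix notation and state the results we quote. In Section \ref{sec:books} we turn circuits into books of $I$-bundles, and in Section \ref{sec:manifolds} we assemble the manifolds. Section \ref{sec:reducing} shows that a Heegaard surface in good position compresses to some $S_x$. Section \ref{sec:sweepouts} uses sweepouts to keep a Heegaard surface in good position throughout an isotopy (Theorem \ref{thm:chain}). Section \ref{sec:hardness} contains the simulation theorem (Theorem \ref{thm:simulation}) and the proof of the Main Theorem.

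\subsection*{Acknowledgements} The argument of Section \ref{sec:sweepouts} adapts Johnson's method of spanning sweepouts \cite{Johnson-stable} and its version for subsurfaces, due to Johnson, Minsky, and Moriah \cite{JMM}. The disc surgery in Lemma \ref{lem:projection} follows Li \cite{Li-images} and Masur and Schleimer \cite{MS}. Encoding a formula in a 3-manifold by means of gluing maps of high distance is the idea of \cite{BDS}. Books of $I$-bundles come from Culler and Shalen \cite{CS}, and collapsing 2-complexes was used to encode hard problems by E\u{g}ecio\u{g}lu and Gonzalez \cite{EG}.

\section{Definitions and Notation}\label{sec:def}

All 3-manifolds are orientable, as are the closed surfaces in them. A Heegaard surface is \defn{stabilized} if it has compressing discs on opposite sides whose boundaries cross once, and \defn{reducible} if it has such discs with the same boundary. An isotopy between Heegaard surfaces is allowed to interchange their sides. The isotopies we construct do not, so the Main Theorem holds with either convention. To \defn{tube} a surface along an arc is to move a regular neighborhood of the arc from one side of the surface to the other.

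\begin{theorem}[\cite{Wald, ST-products}]\label{thm:standard}
In an irreducible 3-manifold, a Heegaard surface of genus at least two is reducible if and only if it is stabilized. If a Heegaard surface $S$ is tubed along an arc in one of its handlebodies and the result is a Heegaard surface, then the result is the stabilization of $S$.
\end{theorem}

Let $H$ be an essential subsurface of a closed surface $P$. A curve in $P$ \defn{cuts} $H$ if it is essential and cannot be isotoped off $H$. Such a curve, put in minimal position, meets $H$ in a nonempty set of vertices of the arc and curve graph of $H$. For curves $c,c'$ cutting $H$, we write $d_H(c,c')$ for the diameter of the union of these sets \cite{MM}. It satisfies the triangle inequality, it is at most $1$ if $c$ and $c'$ are disjoint, and it is bounded by a universal function of their intersection number.

\begin{theorem}[Gadre--Tsai \cite{GT}]\label{thm:GT}
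There is a constant $c_0>0$ with the following property. If $H$ is a compact connected orientable surface with at least five boundary components, $\psi$ is a pseudo-Anosov map of $H$, and $\mu$ is an essential non-peripheral curve, then $d_H(\mu,\psi^r(\mu))\geq c_0 r/\chi(H)^2$ for all $r\geq1$.
\end{theorem}

The \defn{solution graph} of a Boolean formula has the satisfying assignments as vertices. Two of them are adjacent if they differ in one variable.

\begin{theorem}[Gopalan--Kolaitis--Maneva--Papadimitriou \cite{GKMP}]\label{thm:GKMP}
Given a 3-CNF formula and two satisfying assignments, it is PSPACE-complete to decide whether they lie in the same component of the solution graph.
\end{theorem}

Throughout, $k\geq1$ is an integer, the number of extra handles our Heegaard surfaces may have. We take $k=1$ except in the proof of part (4) of the Main Theorem. ``Polynomial'' means polynomial in $k$ and in the size of the given circuits or formulas.

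\section{Books of $I$-bundles}\label{sec:books}

\subsection{Collapsing}

\begin{definition}
A \defn{page} is the orientable $I$-bundle over a compact connected non-orientable surface which has nonempty boundary and Euler characteristic less than $-k$. Its \defn{ends} are its vertical boundary annuli. A \defn{binding} is a solid torus. A \defn{book} is obtained from finitely many pages and bindings by gluing some of the ends to disjoint longitudinal annuli on the boundaries of the bindings. A binding \defn{carries} the ends glued to it. The remaining ends are \defn{loose}.

Suppose there are no loose ends. If a binding carries exactly one end, then deleting that binding and the corresponding page is a \defn{collapse}. A \defn{core} is a nonempty set of pages such that no binding carries exactly one end belonging to those pages.
\end{definition}

The \defn{defect} of a compact 3-manifold $X$ is the maximum of $\dim H_2(X;\mc{L})$ over all local systems $\mc{L}$ of rank one over the field $\F_4$. A handlebody has defect zero.

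\begin{lemma}\label{lem:collapse}
Let $X$ be a connected book without loose ends.
\begin{enumerate}
\item Suppose $X'$ is obtained from $X$ by collapses. If two arcs are properly embedded in both $X$ and $X'$, and are isotopic in $X'$, then they are isotopic in $X$.
\item If all the pages can be removed by collapses, then $X$ is a handlebody. Otherwise $X$ has a core.
\item If $X$ has $d$ pairwise disjoint cores, then its defect is at least $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a single collapse. The deleted binding is just a collar on the end it carries. The base of the deleted page is obtained from collars of its other boundary circles by attaching 0-handles and 1-handles. So $X$ is obtained in the same way from a regular neighborhood of $X'$. During an isotopy of arcs, the endpoints can be kept away from the feet of the 1-handles, and this proves (1). If all the pages can be removed, then $X$ is built from solid tori, 0-handles, and 1-handles, so it is a handlebody. If the process gets stuck, the remaining pages form a core. This proves (2).

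For (3), take $\mc{L}$ to be trivial on each page and binding. Across each end $e$, identify the two trivializations by a scalar $\lambda_e\neq0$. In $\F_4$, zero is a sum of $r$ nonzero elements for every $r\geq2$. So we can choose the scalars in such a way that, for each of the $d$ cores and each binding, the scalars on the ends of that core carried by that binding sum to zero. The characteristic is two, so the base of each page has a fundamental class. The sum of these classes over a core extends across the bindings to a 2-cycle. The $d$ cycles involve disjoint sets of pages, so they are independent.
\end{proof}

\begin{lemma}\label{lem:incompressible}
Let $X$ be a connected book in which each binding carries at least two ends. Then the complement of the loose ends in $\bdd X$ is connected and incompressible.
\end{lemma}

\begin{proof}
The horizontal boundary of a page is connected. Those of pages which are consecutive around a binding are joined by an annulus. So the surface is connected.

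Suppose there is a compressing disc, and choose one meeting the glued ends minimally. Then each component of the intersection is a spanning arc of an end. An outermost one cuts off a disc lying in a page or in a binding. The first is impossible, because a fiber is not homotopic rel endpoints into the horizontal boundary. The second is impossible, because the endpoints of the arc lie in different components of the complement of the ends in the boundary of the binding. So the disc lies in a single page or binding, where its boundary is inessential.
\end{proof}

\subsection{Programs}

\begin{definition}
Let $\Lambda$ be a finite set with at least two elements. A \defn{program} on $\Lambda$ is a connected book $X$ in which each binding carries at least two ends, with a distinguished page $s_i$ for each $i\in\Lambda$. Each $s_i$ has two loose ends, and there are no other loose ends.

For $z\subset\Lambda$ we form a book $X(z)$ without loose ends as follows. If $i\in z$, glue each loose end of $s_i$ to a new binding of its own. If $i\notin z$, glue both to a single new binding. In the second case the new binding contains a properly embedded annulus separating the two ends, and we let $\tau_i$ be a spanning arc of that annulus.
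\end{definition}

Thus $s_i$ can be collapsed at once in $X(z)$ if $i\in z$. We describe a program by listing its bindings, giving each page as many ends as the list requires. The \defn{rule} $p_1,\dots,p_r\Rightarrow q$ is a binding which carries two ends of each page $p_j$ and one end of the page $q$. It can be used to collapse $q$ once all the $p_j$ are gone. It can never be used to collapse a $p_j$.

\begin{lemma}\label{lem:circuit}
Let $f$ be a Boolean function on the subsets of $\Lambda$, given by a circuit of AND and OR gates. Suppose that $f(\Lambda)=1$ and that $f$ vanishes on sets with at most one element. Then one can construct in polynomial time a program $X$, with a page $\sigma$, such that:
\begin{enumerate}
\item $X(z)$ is a handlebody if and only if $f(z)=1$.
\item If $f(z)=0$ and $f(z\cup\{i\})=1$, then $\tau_i$ is isotopic in $X(z)$ to a fiber of $\sigma$.
\end{enumerate}
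\end{lemma}

\begin{proof}
For each $i$, the function $f_i(z)=f(z\cup\{i\})$ is monotone and not constant. Obtain a circuit for it from the circuit for $f$, and call its output gate $o_i$. Use different gates for different $i$, but the same inputs. The pages of $X$ are the inputs $s_i$, the gates of all these circuits, and one more page $\sigma$. The bindings are:
\begin{itemize}
\item the rule $a,b\Rightarrow c$ for each gate $c=a\wedge b$;
\item the rules $a\Rightarrow c$ and $b\Rightarrow c$ for each gate $c=a\vee b$;
\item for each $i$, a binding $T_i$ carrying one end of each of $s_i$, $o_i$, and $\sigma$;
\item the rule $\sigma\Rightarrow p$ for each page $p\neq\sigma$.
\end{itemize}

As long as $\sigma$ is present, the other pages which can be collapsed in $X(z)$ are exactly the $s_i$ with $i\in z$ and the gates which are true on $z$. The page $\sigma$ can only be collapsed through some $T_i$. So it can be collapsed if and only if $f_i(z)=1$ for some $i\in z$, that is, if and only if $f(z)=1$. Once $\sigma$ is gone, every page can be collapsed. Now (1) follows from Lemma \ref{lem:collapse}.

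In the situation of (2) we have $i\notin z$, and we can collapse $o_i$ while keeping $s_i$ and $\sigma$. Then $T_i$ carries exactly two ends, and so does the binding containing $\tau_i$. The $I$-bundle structures of $s_i$ and $\sigma$ extend across these two bindings, giving an $I$-bundle over a connected surface in which $\tau_i$ is a fiber. Any two fibers are isotopic, so (2) follows from Lemma \ref{lem:collapse}(1).
\end{proof}

\begin{lemma}\label{lem:clauses}
Let $\mc{C}$ be a nonempty collection of nonempty subsets of $\Lambda$. Then one can construct in polynomial time a program $X$ such that:
\begin{enumerate}
\item If $z$ meets every member of $\mc{C}$, then $X(z)$ is a handlebody.
\item If $z$ misses $d$ pairwise disjoint members of $\mc{C}$, then $X(z)$ has defect at least $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the pages $s_i$ and one page for each member $c_1,\dots,c_r$ of $\mc{C}$. The bindings are the rules $s_i\Rightarrow c_j$ for $i\in c_j$ and the rules $c_1,\dots,c_r\Rightarrow s_i$ for all $i$. In case (1) we collapse the $s_i$ with $i\in z$, then all the $c_j$, and then the remaining $s_i$. If $z$ misses $c_j$, then $c_j$ and the $s_i$ with $i\in c_j$ form a core. Both claims follow from Lemma \ref{lem:collapse}.
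\end{proof}

\section{The manifolds}\label{sec:manifolds}

\subsection{The construction}

Let $X^-$ and $X^+$ be programs on the same set $\Lambda$, and let $n=|\Lambda|$. By adding crosscaps to the base of a page, we may assume that $\chi(X^-)=\chi(X^+)$. Let $V^\pm$ be the boundary connected sum of $X^\pm$ with a solid torus, formed away from the loose ends. Let $\mu_\pm\subset\bdd V^\pm$ be a meridian of that solid torus. By Lemma \ref{lem:incompressible}, the complements of the loose ends in $\bdd V^-$ and in $\bdd V^+$ are both homeomorphic to one connected surface $H$. It has $4n$ boundary circles, and $\chi(H)<-2k$. Put
\[
g_0=1-\chi(H)/2 \qquad\text{and}\qquad g=g_0+k.
\]
Note that $g_0\geq3$.

Let $O$ be an octagon whose sides are, in cyclic order, black, neutral, white, neutral, black, neutral, white, neutral. For each $i\in\Lambda$ take a copy $Y_i$ of $O\times S^1$, called a \defn{switch}. Its boundary is divided into two black, two white, and four neutral annuli. Glue $\bdd H\times[-2,2]$ to the $4n$ neutral annuli, orientably, so that $H\times\{-2\}$ abuts the black annuli. The result has two boundary components. One is the union of $H\times\{-2\}$ and the black annuli. Fill it in with $V^-$, so that the two loose ends of $s_i$ go to the two black annuli of $Y_i$. Fill in the other with $V^+$, using the white annuli in the same way. Call the resulting closed manifold $M$.

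We now regard $\mu_-$ and $\mu_+$ as curves in $H$. We require that
\begin{equation}\label{eq:distance}
d_H(\mu_-,\mu_+)>Cg,
\end{equation}
where $C$ is a universal constant which will be specified in the proof of Lemma \ref{lem:probe}.

\begin{lemma}\label{lem:polynomial}
A triangulation of such a manifold $M$ can be constructed in polynomial time.
\end{lemma}

\begin{proof}
The pages, bindings, and switches have evident triangulations of polynomial size. The cut-and-paste proof of the classification of surfaces runs in polynomial time \cite{VY}. It gives gluing maps as above, simplicial on subdivisions of polynomial size, for which $\mu_-=\mu_+$. Penner's construction \cite{Penner}, applied to a standard filling system of curves in $H$, gives a pseudo-Anosov map $\psi$ which is a product of polynomially many Dehn twists about edge paths of polynomial length. Compose the gluing map of $V^+$ with $\psi^r$. By Theorem \ref{thm:GT}, a polynomial value of $r$ achieves \eqref{eq:distance}. Each Dehn twist is realized by polynomially many bistellar moves, hence by inserting a copy of $H\times I$ with polynomially many tetrahedra.
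\end{proof}

\subsection{States}

Let $H_s=H\times\{s\}$. This surface meets each switch in four circles. They lie over four points of $\bdd O$, and there are two ways to join these points by disjoint arcs.

\begin{definition}
A \defn{state} is a subset $x\subset\Lambda$. The surface $S_x$ is the union of $H_s$, for some $|s|<1$, with two vertical annuli in each switch $Y_i$. These are parallel to the white annuli if $i\in x$ and to the black annuli if $i\notin x$. The level $s$ will not matter. The surface $S_x$ is connected and has genus $g_0$. It separates $M$ into a black side $B_x\supset V^-$ and a white side $W_x\supset V^+$.
\end{definition}

If $i\in x$, then $B_x\cap Y_i$ is one solid torus meeting both black annuli, and $W_x\cap Y_i$ is two solid tori meeting one white annulus each. If $i\notin x$, the colors are reversed. So, absorbing the collars in $H\times[-2,2]$,
\begin{equation}\label{eq:sides}
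B_x\cong X^-(\Lambda-x)\,\natural\,(S^1\times D^2)
\qquad\text{and}\qquad
W_x\cong X^+(x)\,\natural\,(S^1\times D^2).
\end{equation}

\begin{definition}
Let $\mc{B}$ be the set of states $x$ for which $B_x$ is a handlebody, and $\mc{W}$ the set of those for which $W_x$ is a handlebody. The \defn{state graph} $\mc{G}$ has vertex set $\mc{B}\cup\mc{W}$. It has an edge joining $x$ to $x'=x\cup\{i\}$ whenever $i\notin x$, $x\in\mc{B}$, and $x'\in\mc{W}$. For such an edge $e$, let $\Sigma_e$ be the result of tubing $S_x$ along the arc $\tau_i\subset W_x$.
\end{definition}

The arc $\tau_i$ has the form $\delta\times\{\text{point}\}$ for an arc $\delta\subset O$. Cutting $W_x$ along the annulus $\delta\times S^1$ gives $W_{x'}$. Removing a neighborhood of $\tau_i$ from this annulus leaves a disc. Hence the white side of $\Sigma_e$ is $W_{x'}$ with a 1-handle attached, and the core of that handle is the arc $\tau_i\subset B_{x'}$. The black side is $B_x$ with a 1-handle attached. This proves:

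\begin{lemma}\label{lem:edge}
The surface $\Sigma_e$ is a Heegaard surface of genus $g_0+1$. It is also obtained, up to isotopy, by tubing $S_{x'}$ along $\tau_i\subset B_{x'}$.
\end{lemma}

Any given $S_x$ or $\Sigma_e$ can clearly be made a subcomplex of the triangulation in polynomial time.

\section{Reducing Heegaard surfaces}\label{sec:reducing}

A \defn{standard probe} is a surface $H_s$ with $|s|<1$. In this section we fix finitely many standard probes, at least one, and let $N$ be the complement in $M$ of a thin open neighborhood of them. A \defn{gap} is a product $H\times[s,s']$ between two consecutive probes. A closed surface in $N$ \defn{crosses} a gap if it meets a vertical arc of the gap an odd number of times. This is unaffected by isotopy in $N$, by compression in $N$, and by discarding components which bound balls in $N$.

\begin{lemma}\label{lem:normal}
The manifold $N$ is irreducible and contains no incompressible torus. Suppose $S\subset N$ is a closed incompressible surface without sphere components which crosses some gap and has $\chi(S)\geq\chi(H)-2k$. Then $S$ crosses only one gap, and it is isotopic in $N$ to a surface $S_x$ whose level lies in that gap.
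\end{lemma}

\begin{proof}
The part of $M$ below the lowest probe and outside the switches is a copy of $V^-$. Likewise we have a copy of $V^+$ above the highest probe. Cut $N$ along the annuli in which it meets the boundaries of the switches, along the glued ends of all pages, and along the two boundary connected sum discs. The resulting blocks are pages, gaps, bindings, switches, and the two solid torus summands. They are handlebodies and the annuli are incompressible, so $N$ is irreducible.

Isotope a closed incompressible surface without sphere components so that it meets the annuli and discs minimally. It then misses the discs and meets the annuli in core curves. Its pieces in the blocks are incompressible, and none is an annulus parallel into one of the cutting annuli. Each piece has boundary, since the blocks are handlebodies. A piece in a binding or switch is an annulus. A piece in a page or gap is horizontal (see \cite[Lemma 3.5]{Li-rank}). So in a gap it is a copy of $H$, and in a page it is a copy of the horizontal boundary. In both cases its Euler characteristic is less than $-2k$. Every component has a piece in a page or gap, so no component is a torus.

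The surface $S$ has a piece in each gap it crosses. By the bound on $\chi(S)$, it has exactly one piece in a gap and none in a page. So it consists of some $H_s$ together with two annuli in each switch. These annuli are isotopic to vertical ones, and so $S$ is some $S_x$.
\end{proof}

We say that a connected surface $\Sigma\subset N$ \defn{separates the probes} if it separates $M$ and each side contains a probe. Suppose also that $\Sigma$ has genus at most $g$. Compress it in $N$ for as long as possible and discard the spheres. The total Euler characteristic of the components other than spheres never decreases, so Lemma \ref{lem:normal} applies to the result, which is therefore isotopic to some $S_x$. We say that $\Sigma$ \defn{reduces} to $x$. It may reduce to several states.

Since $\Sigma$ crosses only one gap, the probes on one side of it all lie below those on the other. Call the side with the lower probes \defn{black} and the other \defn{white}. The genus of $\Sigma$ is $g_0+j$ for some $0\leq j\leq k$. A reduction uses exactly $j$ compressions along non-separating curves. It uses at most $j$ along separating curves, since each of these adds a component which must later be compressed to a sphere. In particular, a surface of genus $g_0$ which separates the probes is incompressible in $N$.

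For the rest of this section there are exactly two probes. In each switch $Y_i$ choose a vertical annulus $A_i$ which separates the two black annuli and has its boundary on the upper probe. Choose another, $A'_i$, which separates the two white annuli and has its boundary on the lower probe. Intersection with the $A_i$, and with the $A'_i$, defines two maps $H_1(N;\F_2)\to\F_2^\Lambda$. Let $E(\Sigma)$ be the image under the first map of the homology of the black side of $\Sigma$ in $N$. Let $E'(\Sigma)$ be the image under the second of the homology of the white side. For $x\subset\Lambda$, write $\F_2^x$ for the corresponding coordinate subspace. Then
\[
E(S_x)=\F_2^x\qquad\text{and}\qquad E'(S_x)=\F_2^{\Lambda-x}.
\]
Indeed, if $i\notin x$ then $A_i$ can be made disjoint from $B_x$. If $i\in x$, there is a loop in $B_x$ which runs through $Y_i$ from one black annulus to the other and closes up in $V^-$. It meets $A_i$ once and misses the other $A_j$. The white side is similar.

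\begin{lemma}\label{lem:coarse}
Suppose a Heegaard surface $\Sigma$ of genus at most $g$ separates the two probes and reduces to both $x$ and $x'$. Then $B_x$ and $W_x$ have defect at most $2k$, and $|x-x'|\leq2k$.
\end{lemma}

\begin{proof}
The reduction to $x$ has at most $2k$ steps. Each step changes the black side either by attaching a 2-handle or by cutting along a disc. A local system on the new black side induces one on the old, by restriction or by extension across the disc, and $\dim H_2$ goes up by at most one in each step. We begin with a handlebody, so we end with a region of defect at most $2k$. The spheres bound balls in $N$, so one component of this region is $B_x$ with some balls removed from its interior. Removing balls does not decrease $\dim H_2$. So $B_x$ has defect at most $2k$, and likewise $W_x$.

Attaching a 2-handle does not change the image of the homology of the black side in $\F_2^\Lambda$. Cutting along a disc replaces the image by a subspace of codimension at most one. So $\F_2^{x}$ and $\F_2^{x'}$ are both subspaces of $E(\Sigma)$ of codimension at most $2k$. This gives $|x-x'|\leq2k$.
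\end{proof}

When there is just one extra handle we can be exact.

\begin{lemma}\label{lem:exact}
Suppose a Heegaard surface $\Sigma$ of genus $g_0+1$ separates the two probes and reduces to both $x$ and $x'$. Then $x$ and $x'$ are vertices of $\mc{G}$, and they are equal or adjacent.
\end{lemma}

\begin{proof}
Suppose the first compressing disc in the reduction to $x$ lies in the black handlebody $U$. If it is non-separating, let $U_1$ be the result of cutting $U$ along it. If it is separating, let $U_1$ be the piece containing the probe. In that case $\bdd U_1$ separates the probes and so has genus at least $g_0$. Hence it has genus exactly $g_0$, and the other piece is a solid torus. In either case $U$ is obtained from the handlebody $U_1$ by attaching a 1-handle in $N$, and $\bdd U_1$ has genus $g_0$. So $\bdd U_1$ is incompressible in $N$, it survives the rest of the reduction, and it is isotopic to $S_x$.

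It follows that $x\in\mc{B}$ and that $\F_2^x$ is a subspace of $E(\Sigma)$ of codimension at most one. The white side of $\Sigma$ is obtained from that of $\bdd U_1$ by drilling out an arc, so $E'(\Sigma)=\F_2^{\Lambda-x}$. Symmetrically, if the first disc is white, then $x\in\mc{W}$ and $E(\Sigma)=\F_2^x$.

So if the two reductions begin on the same side, then $x=x'$. If, say, the reduction to $x$ begins on the black side and the reduction to $x'$ on the white side, then $x\in\mc{B}$, $x'\in\mc{W}$, $x\subset x'$, and $|x'-x|\leq1$.
\end{proof}

\section{Sweepouts}\label{sec:sweepouts}

An arbitrary Heegaard surface need not miss the standard probes, so we now allow the probes to move. Let $P=S_\nil$. It is the union of $H$ and $2n$ annuli.

\subsection{Discs}

\begin{lemma}\label{lem:projection}
If $D$ is a compressing disc for $P$ in $B_\nil$, then $\bdd D$ cuts $H$ and $d_H(\bdd D,\mu_-)\leq4$. The same holds for $W_\nil$ and $\mu_+$.
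\end{lemma}

\begin{proof}
We treat $W_\nil$; the other side is the same. It is obtained from $V^+$ by attaching solid tori along the loose ends. So $\pi_1(V^+)$ injects into $\pi_1(W_\nil)$, and the annuli $P-H$ are incompressible in $W_\nil$. Hence $\bdd D$ cuts $H$.

First we show that a compressing disc $F$ with $\bdd F\subset H$ can be made disjoint from $\mu_+$. By Dehn's lemma we may assume that $F\subset V^+$. Choose it to meet the disc bounded by $\mu_+$ minimally, and suppose they meet. Cutting $V^+$ along that disc gives $X^+$, with two scars on its boundary. An outermost subdisc of $F$ lies in $X^+$, and meets $\bdd F$ in an arc with both ends on one scar. By Lemma \ref{lem:incompressible} this arc cuts off a disc from the complement of the loose ends in $\bdd X^+$. By minimality that disc contains the second scar. Every arc of $\bdd F$ leaving the second scar must then end on the first. So $\bdd F$ has more endpoints on the first scar than on the second, which is absurd.

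Now put $\bdd D$ in minimal position with respect to $\bdd H$. If $\bdd D\subset H$ we are done, so assume not. Call a compressing disc \emph{short} if its boundary meets $P-H$ in at most one arc, and that arc spans its annulus and misses $\bdd D$. The disc bounded by $\mu_+$ is short. Choose a short disc $F$ meeting $D$ minimally. Then $F\cap D$ contains no circles.

We claim that some component $\beta$ of $\bdd D\cap H$ misses $\bdd F$. If not, take an outermost subdisc of $D$ cut off by $F$, and let $\omega$ be the arc in which it meets $\bdd D$. The arc $\omega$ contains no whole component of $\bdd D\cap H$, so it crosses $P-H$ at most once. Surgery on $F$ along the subdisc gives two discs, each meeting $D$ in fewer arcs. One of them, $F_1$, is made from a part of $F$ which misses $P-H$. If $F_1$ is essential, then it is short. If $F_1$ is inessential, its boundary cannot cross an annulus exactly once. Then $\omega\subset H$, and the other disc is essential and short. Either case contradicts the choice of $F$.

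If $\bdd F$ crosses an annulus of $P-H$, then the frontier of a neighborhood of the union of $F$ and that annulus is a compressing disc $F'$ which is disjoint from $F$ and has boundary in $H$. Otherwise let $F'=F$. Now $\beta$, $\bdd F\cap H$, $\bdd F'$, $\mu_+$ is a path in the arc and curve graph of $H$, and the lemma follows.
\end{proof}

\subsection{Probes}

The copies of $S_\nil$ at the levels $|s|<1$ can be drawn so that they fill a product $P\times(-1,1)$. Enlarge this product on each side to a compressionbody by adding a neighborhood of the disc bounded by $\mu_\pm$. Then delete the negative boundaries of the two compressionbodies and the cores $e_\pm$ of their 1-handles. What remains is an open set $P\times\R\subset M$ extending $P\times(-1,1)$. Write $P_s=P\times\{s\}$, and let $h$ be the projection to $\R$. For each interior point of $e_\pm$, as $s\to\pm\infty$ the level $P_s$ contains a copy of $\mu_\pm$ which shrinks to that point.

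\begin{definition}
A \defn{probe} is a subsurface of a level $P_s$ which is isotopic in $P_s$ to $H\times\{s\}$. A closed surface in $M$ is \defn{generic} if it contains neither $e_-$ nor $e_+$, and the restriction of $h$ to it has at most three critical points on each level, each of the form $\pm u^2\pm v^j$ with $2\leq j\leq4$.
\end{definition}

By multijet transversality, a two-parameter family of embedded surfaces consists of generic surfaces after a small perturbation (see \cite{Cerf}).

\begin{lemma}\label{lem:probe}
Every generic connected surface $\Sigma\subset M$ of genus at most $g$ is disjoint from some probe.
\end{lemma}

\begin{proof}
Suppose that, for some regular value $s$, no curve of $\Sigma\cap P_s$ cuts $H$. Then there is a copy of $H$ in $P_s$ which misses the essential curves of $\Sigma\cap P_s$. A spine of it can be moved off the discs bounded by the inessential curves. A regular neighborhood of that spine is the probe we want. So we may assume that every regular level contains a curve of $\Sigma$ which cuts $H$.

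Choose regular values $s_0<\dots<s_r$ with at most one critical value between any two consecutive ones. Since $\Sigma$ contains neither $e_-$ nor $e_+$, we may choose them so that $\Sigma$ misses a copy of $\mu_-$ in $P_{s_0}$ and a copy of $\mu_+$ in $P_{s_r}$. For each $l$ choose a curve $c_l\subset\Sigma\cap P_{s_l}$ which cuts $H$. The curves of $\Sigma$ just below and just above a critical level are parallel in $P$ outside at most three discs. Within each disc, each of the two families has at most two arcs. So $c_l$ and $c_{l+1}$ have intersection number at most $12$, and
\[
d_H(c_l,c_{l+1})\leq C_1
\]
for a universal constant $C_1$.

Call $l$ \emph{low} if $d_H(c_l,\mu_-)\leq5$ and \emph{high} if $d_H(c_l,\mu_+)\leq5$. Then $0$ is low and $r$ is high. Let $i$ be the last low index, and let $j$ be the first high index with $j\geq i$. Let $\mc{A}$ be the set of curves of $\Sigma\cap P_{s_l}$, for $i<l<j$, which are essential in $P$.

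Every curve of $\mc{A}$ is essential in $\Sigma$. For suppose that one at level $s_l$ bounds a disc in $\Sigma$, and take an innermost such curve at that level. The interior of its disc meets $P_{s_l}$ only in curves which are inessential in $P$. So the curve is null-homotopic on one side of $P_{s_l}$, and it bounds a compressing disc there. By Lemma \ref{lem:projection}, $l$ is low or high, a contradiction. Hence $\mc{A}$ falls into at most $3g$ families of curves which are parallel in $\Sigma$.

Let $R=P\times[s_{i+1},s_{j-1}]$. Suppose that $c,c'\in\mc{A}$ cobound an annulus $A\subset\Sigma$ whose interior contains no curve of $\mc{A}$. Suppose that $A$ enters $R$ as it leaves $c$. Then the component of $A\cap R$ containing $c$ is a planar surface, each of whose other boundary curves is either $c'$ or inessential in $P$. As $c$ is essential in $P$, it follows that $c$ and $c'$ are isotopic in $P$. The same holds with $c$ and $c'$ interchanged. So either $c$ and $c'$ are isotopic in $P$, or both lie in $\bdd R$. Consequently, in each parallel family, either all the curves are isotopic in $P$, or each is isotopic in $P$ to a curve of $\mc{A}$ lying in $\bdd R$. The curves in one level of $\bdd R$ are disjoint, so they represent at most $3g$ isotopy classes. In all, $\mc{A}$ represents at most $9g$ isotopy classes in $P$.

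The sequence $c_i,\dots,c_j$ therefore takes at most $9g+2$ values, and so
\[
d_H(\mu_-,\mu_+)\leq 10+(9g+2)C_1.
\]
This contradicts \eqref{eq:distance} if we take $C=10+11C_1$.
\end{proof}

Given finitely many probes on different levels, there is a compactly supported diffeomorphism of $P\times\R$ which makes them standard and has the form
\[
(p,s)\mapsto(\psi_s(p),\lambda(s)),
\]
with $\lambda$ increasing and each $\psi_s$ isotopic to the identity. It extends to a diffeomorphism of $M$ isotopic to the identity. We use it to transfer the definition of reduction to arbitrary probes.

The choice of diffeomorphism does not matter. The identity component of the diffeomorphism group of $P$ is contractible \cite{EE}, and its subgroup preserving $H$ is connected. So suppose a diffeomorphism of the above form takes some standard probes to standard probes. It can be deformed, without changing the images of those probes, to one of the form $(p,s)\mapsto(p,\lambda(s))$ supported where $|s|<1$. Such a map changes only the level at which $S_x$ is drawn.

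\subsection{Following an isotopy}

\begin{lemma}\label{lem:interval}
Let $\Sigma_b$, $0<b<1$, be a sweepout of $M$ by generic Heegaard surfaces of genus at most $g$, running from a spine of one handlebody to a spine of the other. Then the set of $b$ for which $\Sigma_b$ separates some pair of probes is a nonempty open interval.
\end{lemma}

\begin{proof}
The set of $b$ for which there is a probe strictly below $\Sigma_b$ is open, and is closed under increasing $b$. It is nonempty, because some level meets the upper spine in finitely many points and a probe in that level can be chosen to avoid them. Likewise the set of $b$ for which there is a probe strictly above $\Sigma_b$ is nonempty, open, and closed under decreasing $b$. By Lemma \ref{lem:probe} these two intervals cover $(0,1)$, so they overlap.
\end{proof}

\begin{theorem}\label{thm:chain}
Let $\Sigma$ and $\Sigma'$ be isotopic Heegaard surfaces of genus at most $g$. Suppose that each separates the standard probes $H_{\pm1/2}$, and that they reduce to $x$ and $x'$. Then there are states $x=x_0,x_1,\dots,x_r=x'$ with the following property. For each $j$, there is a Heegaard surface isotopic to $\Sigma$ which separates a pair of standard probes and reduces to both $x_{j-1}$ and $x_j$.
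\end{theorem}

\begin{proof}
Take a sweepout with $\Sigma$ as its middle level and move it by an ambient isotopy taking $\Sigma$ to $\Sigma'$. This gives surfaces $\Sigma_{a,b}$, for $0\leq a\leq1$ and $0<b<1$, with $\Sigma_{0,1/2}=\Sigma$ and $\Sigma_{1,1/2}=\Sigma'$. Perturb the ambient isotopy so that all of these surfaces are generic. This moves $\Sigma$ and $\Sigma'$ only by small isotopies, which do not affect their reductions.

Let $\Omega$ be the set of $(a,b)$ for which $\Sigma_{a,b}$ separates some pair of probes. It is open. By Lemma \ref{lem:interval} it meets each line $a=\text{constant}$ in a nonempty interval, so it is connected. Choose a path in $\Omega$ from $(0,1/2)$ to $(1,1/2)$, and call the surfaces along it $\Sigma(\theta)$.

By compactness there are parameters $0=\theta_0\leq\theta_1\leq\dots\leq\theta_r=1$ and pairs of probes $\Pi_1,\dots,\Pi_r$ such that $\Sigma(\theta)$ separates $\Pi_j$ for all $\theta\in[\theta_{j-1},\theta_j]$. We may take $\Pi_1$ and $\Pi_r$ to be the standard pair, and $r\geq3$. After small vertical shifts of the other pairs, the four probes of $\Pi_j\cup\Pi_{j+1}$ lie on different levels.

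For $0<j<r$, let $x_j$ be a state to which $\Sigma(\theta_j)$ reduces with respect to all four probes of $\Pi_j\cup\Pi_{j+1}$. The surface $S_{x_j}$ separates each of the two pairs and has genus $g_0$, so it is incompressible in the complement of either pair. Thus $\Sigma(\theta_j)$ reduces to $x_j$ with respect to $\Pi_j$ alone, and also with respect to $\Pi_{j+1}$ alone. Put $x_0=x$ and $x_r=x'$. The surfaces $\Sigma(\theta_{j-1})$ and $\Sigma(\theta_j)$ are isotopic in the complement of $\Pi_j$. So $\Sigma(\theta_j)$ reduces to both $x_{j-1}$ and $x_j$ with respect to $\Pi_j$. Making $\Pi_j$ standard completes the proof.
\end{proof}

\begin{corollary}\label{cor:hyperbolic}
The manifold $M$ is hyperbolic and has Heegaard genus at least $g_0$. Every Heegaard surface of genus $g_0$ is isotopic to $S_y$ for some $y\in\mc{B}\cap\mc{W}$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:interval}, a Heegaard surface of genus at most $g$ can be isotoped to separate two standard probes. So its genus is at least $g_0$. If its genus is $g_0$, then it is incompressible in the complement of the probes, and so it is isotopic to some $S_y$. Both sides of $S_y$ are then handlebodies.

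By Lemma \ref{lem:probe}, any sphere or torus in $M$ can be isotoped off a standard probe. So by Lemma \ref{lem:normal}, $M$ is irreducible and contains no incompressible torus. An irreducible Seifert fibered space with no incompressible torus has Heegaard genus at most two, and $g_0\geq3$. By geometrization, $M$ is hyperbolic.
\end{proof}

\section{Hardness}\label{sec:hardness}

\subsection{One extra handle}

\begin{theorem}[Simulation]\label{thm:simulation}
Let $k=1$, and let $f^-$ and $f^+$ be functions as in Lemma \ref{lem:circuit}. Let $M$ be built from the corresponding programs. Then
\[
\mc{B}=\{x: f^-(\Lambda-x)=1\}\qquad\text{and}\qquad\mc{W}=\{x:f^+(x)=1\},
\]
and the following hold for all edges $e,e'$ of $\mc{G}$.
\begin{enumerate}
\item $\Sigma_e$ and $\Sigma_{e'}$ are isotopic if and only if $e$ and $e'$ lie in the same component of $\mc{G}$.
\item $\Sigma_e$ is stabilized if and only if the component containing $e$ has a vertex in $\mc{B}\cap\mc{W}$.
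\item If $\mc{B}\cap\mc{W}=\nil$, then $\Sigma_e$ has minimal genus.
\end{enumerate}
\end{theorem}

\begin{proof}
The descriptions of $\mc{B}$ and $\mc{W}$ follow from \eqref{eq:sides} and Lemma \ref{lem:circuit}(1). Conclusion (3) follows from Corollary \ref{cor:hyperbolic}.

Suppose that $e$ and $e'$ share a vertex $x$. By Lemma \ref{lem:edge}, both $\Sigma_e$ and $\Sigma_{e'}$ are obtained by tubing $S_x$. If $x\in\mc{B}\cap\mc{W}$, then both are the stabilization of $S_x$, by Theorem \ref{thm:standard}. If $x\notin\mc{W}$, then both edges lead from $x$ to larger states, and both tubes lie in $W_x$. By Lemma \ref{lem:circuit}(2), the cores of both tubes are isotopic in $W_x$ to a fiber of the page $\sigma$. If $x\notin\mc{B}$, the same argument applies in $B_x$. So in every case $\Sigma_e$ is isotopic to $\Sigma_{e'}$. This proves the ``if'' directions of (1) and (2).

Draw $S_x$ at level $0$. The tube of $\Sigma_e$ lies in a switch, so $\Sigma_e$ separates the probes $H_{\pm1/2}$ and reduces to an endpoint of $e$. If $\Sigma_e$ is isotopic to $\Sigma_{e'}$, then Theorem \ref{thm:chain} and Lemma \ref{lem:exact} give a path in $\mc{G}$ from $e$ to $e'$.

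Finally, suppose that $\Sigma_e$ is stabilized. By Corollary \ref{cor:hyperbolic}, it is isotopic to the stabilization of $S_y$ for some $y\in\mc{B}\cap\mc{W}$. Perform this stabilization in a small ball, so that the resulting surface separates the probes and reduces to $y$. The same two results then give a path from $e$ to $y$.
\end{proof}

\begin{proof}[Proof of parts (1)--(3) of the Main Theorem]
Let $\varphi$ be a 3-CNF formula with satisfying assignments $u$ and $v$. We may assume that it has at least two variables and at least one clause, and that no variable occurs twice in a clause. Let $\Lambda$ be the set of literals. Regard a clause as a set of literals, and an assignment as the set of literals it makes true. Call $\{\ell,\bar\ell\}$ a \emph{pair}. Define
\begin{align*}
\mc{W}&=\{x: x\text{ meets every clause and every pair}\},\\
\mc{B}_0&=\{x: x\text{ contains no pair, and $x$ misses some pair}\},\\
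\mc{B}_1&=\mc{B}_0\cup\{v\}.
\end{align*}
Membership of $x$ in $\mc{W}$ is decided by a small monotone circuit in $x$. Membership in $\mc{B}_0$ is decided by a small monotone circuit in $\Lambda-x$. So is membership in $\mc{B}_1$, since $x\in\mc{B}_1$ if and only if $x\in\mc{B}_0$ or $x\subset v$. These circuits satisfy the hypotheses of Lemma \ref{lem:circuit}. By Lemma \ref{lem:polynomial} and Corollary \ref{cor:hyperbolic}, the corresponding manifolds are hyperbolic and are constructed in polynomial time. Let $e$ be an edge joining $u$ to a set obtained from $u$ by deleting one literal, and define $e'$ in the same way for $v$.

First take $\mc{B}=\mc{B}_0$, so that $\mc{B}\cap\mc{W}=\nil$. The edges of $\mc{G}$ are exactly those which join a satisfying assignment to the result of deleting one of its literals. Two satisfying assignments have a common neighbor in $\mc{G}$ if and only if they differ in one variable. By Theorem \ref{thm:simulation}, the surfaces $\Sigma_e$ and $\Sigma_{e'}$ have minimal genus, and they are isotopic if and only if $u$ and $v$ lie in the same component of the solution graph. With Theorem \ref{thm:GKMP}, this proves (3).

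Now take $\mc{B}=\mc{B}_1$, so that $\mc{B}\cap\mc{W}=\{v\}$. The only new edges join $v$ to the sets $v\cup\{\ell\}$, and these sets have no other neighbors. So $\Sigma_e$ is stabilized if and only if $u$ and $v$ lie in the same component of the solution graph. This proves (1); the equivalence with reducibility is Theorem \ref{thm:standard}. The surface $\Sigma_{e'}$ is always stabilized. If $u$ and $v$ lie in the same component, then $\Sigma_e$ is isotopic to $\Sigma_{e'}$. If not, then $\Sigma_e$ is unstabilized, so no homeomorphism of $M$ takes it to $\Sigma_{e'}$. This proves (2).
\end{proof}

\subsection{Many extra handles}

\begin{proof}[Proof of part (4) of the Main Theorem]
Let $\varphi$, $u$, and $v$ be as before. Let $k$ be the length of $\varphi$, and put $K=6k+1$. Let $\Lambda$ consist of $K$ copies of each literal. We use the programs of Lemma \ref{lem:clauses}. For $X^+$, take all the sets obtained from a clause by choosing one copy of each of its literals. For $X^-$, take all the sets consisting of one copy of a literal and one copy of its negation. By \eqref{eq:sides}, a state $x$ lies in $\mc{B}\cap\mc{W}$ provided that
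\begin{itemize}
\item each clause has a literal all of whose copies lie in $x$, and
\item each pair has a literal none of whose copies lies in $x$.
\end{itemize}
For a satisfying assignment $w$, let $\hat w$ be the set of all copies of its literals. Then $S_{\hat w}$ is a Heegaard surface, and it has minimal genus by Corollary \ref{cor:hyperbolic}. Let $\Sigma=S_{\hat u}$ and $\Sigma'=S_{\hat v}$.

Suppose that $w$ and $w'$ are adjacent in the solution graph. Each clause then contains a literal common to $w$ and $w'$. Pass from $\hat w$ to $\hat w'$ by deleting the copies of the old literal one at a time and then adding the copies of the new one. Every state along the way lies in $\mc{B}\cap\mc{W}$. For each step $e$, the surface $\Sigma_e$ is the stabilization of the surfaces at both ends of $e$, by Lemma \ref{lem:edge} and Theorem \ref{thm:standard}. So if $u$ and $v$ lie in the same component of the solution graph, then $\Sigma$ and $\Sigma'$ are isotopic after one stabilization.

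Conversely, suppose that $\Sigma$ and $\Sigma'$ are isotopic after $k$ stabilizations. Performing these in small balls gives surfaces of genus $g$ which reduce to $\hat u$ and $\hat v$. By Theorem \ref{thm:chain} and Lemma \ref{lem:coarse}, there are states $\hat u=x_0,\dots,x_r=\hat v$ such that $|x_{j-1}-x_j|\leq2k$ and each $B_{x_j}$ and $W_{x_j}$ has defect at most $2k$. By Lemma \ref{lem:clauses}(2), for each $j$:
\begin{itemize}
\item each clause has a literal with at most $2k$ copies missing from $x_j$, and
\item each pair has a literal with at most $2k$ copies in $x_j$.
\end{itemize}

Let $\rho_j$ be the set of literals with at least $K-2k$ copies in $x_j$. Then $\rho_j$ meets every clause and contains no pair. So the assignments containing $\rho_j$ form a nonempty subcube $Q_j$ of the solution graph. If $\ell\in\rho_{j-1}$, then $x_j$ contains at least $K-4k>2k$ copies of $\ell$. It therefore contains at most $2k$ copies of $\bar\ell$, and so $\bar\ell\notin\rho_j$. Thus $\rho_{j-1}\cup\rho_j$ contains no pair, and $Q_{j-1}$ meets $Q_j$. As $Q_0=\{u\}$ and $Q_r=\{v\}$, the assignments $u$ and $v$ lie in the same component of the solution graph.

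The number $t$ of tetrahedra is bounded by a fixed power of $k$, so $k\geq t^\epsilon$ for a universal $\epsilon>0$. Theorem \ref{thm:GKMP} completes the proof.
\end{proof}

\end{document}
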